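# Long-time dynamics of small solutions to the 1d cubic nonlinear Schrödinger equation with a noisy or periodically driven potential

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the cubic nonlinear Schrödinger equation (NLS) on the line with a compactly supported, time-dependent potential that is neither small nor decaying in time. We prove sharp decay and modified scattering for small solutions in two settings. In the first, an arbitrary static potential is perturbed by an arbitrary nonzero localized white noise. No spectral assumption is needed, and the conclusion holds with probability close to one. In the second, the potential is periodic in time and has no Floquet eigenvalue or threshold resonance.

## 1. Introduction

This paper concerns the large-time behavior of small solutions to
$$
i\,du=\big(-\partial_x^2u+V(t,x)u+\kappa|u|^2u\big)\,dt+\sigma(x)\,u\circ dB,\qquad \kappa=\pm1,\qquad u(1)=u_0 .\tag{1.1}
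$$
Here $V$ and $\sigma$ are real, $B$ is a real Brownian motion, and $\circ$ is the Stratonovich product. The deterministic case $\sigma=0$ is included. Starting at $t=1$ is only a matter of convenience.

We have two aims:

- to prove modified scattering when the linear flow is non-autonomous, so that no distorted Fourier transform is available;
- to show that a localized noise of any strength disperses the small solutions of a trapping potential, including its solitary waves.

### 1.1. Background and previous results

#### 1.1.1. Static potentials

When $V=\sigma=0$, small localized solutions decay like $t^{-1/2}$ and acquire a logarithmic phase correction. See Ozawa [O], Hayashi–Naumkin [HN], Lindblad–Soffer [LS], Kato–Pusateri [KP], Ifrim–Tataru [IT], and, for the integrable approach, Deift–Zhou [DZ]. Static potentials without bound states were treated by Naumkin [N], Delort [De], Germain–Pusateri–Rousset [GPR], Masaki–Murphy–Segata [MMS] and Chen–Pusateri [CP1]. For non-generic potentials, see [CP2] and Polneau [Po].

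The closest work to ours is that of Chen [C]. He shows that, for a generic potential with one eigenvalue, a small solution splits into a solitary wave and radiation with modified scattering. The radiation equation in [C] contains small localized linear terms that oscillate in time and do not decay. Chen controls their effect on the weighted norm by local smoothing estimates with a weight in $t$, together with the Fourier transform in time and integration by parts in time. We take this idea as our starting point.

#### 1.1.2. Time-dependent and random potentials

Linear scattering for periodic potentials goes back to Yajima [Y] and Howland [H]. Local decay and Strichartz estimates were proved in dimensions at least three by Galtbayar–Jensen–Yajima [GJY] and Goldberg [G]. Rodnianski–Schlag [RS] treat small time-dependent potentials in three dimensions. Ionization by periodic forcing is studied in [SW, CCLR], and for the three-dimensional NLS in [CKP]. See also Oh–Pasqualotto–Tang [OPT] for a commutator approach to variable coefficients, and Pillet [Pi] for Markovian potentials.

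Well-posedness of the stochastic NLS in the energy space is due to de Bouard–Debussche [dBD]. The scattering results known to us assume that the noise decays in time (Herr–Röckner–Zhang [HRZ], Fan–Zhao [FZ]) or is small (Fan–Xu–Zhao [FXZ], in three dimensions). They concern short-range nonlinearities.

We know of no earlier result on the asymptotics of (1.1) for a persistent noise, or for a persistent periodic potential of arbitrary size.

### 1.2. Main result

**Assumptions on the potentials.** We assume that $V$ is deterministic and measurable, that $\sup_t\|V(t)\|_{W^{1,\infty}}+\|\sigma\|_{W^{1,\infty}}<\infty$, and that both functions vanish for $|x|\ge1$. Any compact support reduces to this one by scaling. We consider two cases.

**(A)** $V$ is independent of $t$, and $\sigma\not\equiv0$.

**(B)** $\sigma=0$, and $V$ has period $2\pi/\omega$ in $t$. Moreover, there is no nonzero solution of $i\psi_t=-\psi_{xx}+V\psi$ such that $e^{i\mu t}\psi$ has period $2\pi/\omega$ for some real $\mu$ and
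$$\psi-c_\pm\in L^2([0,2\pi/\omega]\times\mathbb R_\pm)\quad\text{for some constants }c_\pm .$$

A solution as in (B) is a Floquet eigenfunction if $c_\pm=0$, and a threshold resonance otherwise.

Both cases are instances of one condition. Put $I=[-3,3]$ and
$$\|f\|_{\mathbb L}^2=\mathbb E\int_1^\infty\!\!\int_I|f|^2\,dx\,dt,\qquad \|f\|_{\mathbb H}^2=\|f\|_{\mathbb L}^2+\|f_x\|_{\mathbb L}^2 .$$

**Definition 1.1.** The pair $(V,\sigma)$ has the *local smoothing property* if solutions of
$$i\,du=(-u_{xx}+Vu+F)\,dt+\sigma u\circ dB,\qquad u(1)=\phi,\tag{1.2}$$
satisfy $\|u\|_{\mathbb L}\lesssim\|\phi\|_{H^1}+\|F\|_{\mathbb L}$ for all deterministic $\phi$ and progressively measurable $F$ supported in $I$.

Let $J=x+2it\partial_x$.

**Theorem 1.2.** *Assume (A) or (B), or more generally the local smoothing property. Fix $0<\delta\le1/100$. There is a constant $C=C(V,\sigma,\delta)$ with the following property. Let*
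$$\varepsilon:=\|u_0\|_{H^1}+\|x^2u_0\|_{L^2}\le\varrho\le1 .$$
*Outside an event of probability at most $C(\varepsilon^2\varrho^{-2}+\varrho^4)$, the solution of (1.1) is global and satisfies*
$$\|u(t)\|_{L^\infty}\le C\varrho\, t^{-1/2},\qquad \|Ju(t)\|_{L^2}\le C\varrho\, t^{\delta},\qquad \int_1^\infty t^{2-2\delta}\|u(t)\|_{H^1(I)}^2dt\le\varrho^2 .\tag{1.3}$$
*Moreover, there is a random bounded continuous function $W$, with $W(0)=0$ and $\|W\|_{L^2}=\|u_0\|_{L^2}$, such that, uniformly in $x$,*
$$u(t,x)=\frac{e^{ix^2/4t}}{\sqrt{2t}}\,W\Big(\frac x{2t}\Big)\exp\Big(-\frac{i\kappa}2\Big|W\Big(\frac x{2t}\Big)\Big|^2\log t\Big)+O\big(\varrho\, t^{-3/4+\delta}\big).\tag{1.4}$$
*If $\sigma=0$ and $\varepsilon$ is small, these conclusions hold with $\varrho$ a constant multiple of $\varepsilon$.*

**Remark 1.3.** The choice $\varrho=\varepsilon^{1/3}$ gives a failure probability $O(\varepsilon^{4/3})$.

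**Remark 1.4.** In case (A), the operator $-\partial_x^2+V$ may have any number of eigenvalues and a zero resonance. Without noise, an eigenvalue produces small solitary waves that never decay. With noise, (1.4) shows that all of the mass is radiated.

**Remark 1.5.** The local smoothing property persists if a perturbation $V_1(t,x)$ of small supremum norm is added to $V$, because $V_1u$ can be treated as a source. No regularity in time is needed. Remark 3.3 gives periodic examples of arbitrary amplitude.

**Remark 1.6.** We do not treat large data or potentials of unbounded support. For the nonlinear stochastic equation, we do not claim that the conclusion holds with probability one. The linear stochastic equation does satisfy an almost sure statement; see Remark 6.1.

### 1.3. Sketch of the ideas

#### 1.3.1. Smoothing with a time weight

We regard the potential and the noise as localized sources for the free equation. As in [C], their contribution to $Ju$ is controlled by the local $L^2_t$ norm of $tu$. Since these terms are not small, they cannot be absorbed directly.

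We first prove an unweighted estimate for the full linear flow, using the Fourier transform in time. For white noise, the Itô correction is an absorbing potential, which removes all eigenvalues and resonances. We then insert the time weight by comparison with Dirichlet problems on two half-lines. The passage from integrated local decay to pointwise decay on a non-stationary background is in the spirit of [MTT].

#### 1.3.2. Slow waves

A new difficulty arises at low frequency. In [C], the oscillating term sends frequencies near the threshold to a region outside the continuous spectrum. A general time-dependent potential instead turns a slow incoming wave into a fast outgoing one.

An $L^2$ bound on $Ju$ controls the local norm of $tu$ on $[1,T]$ only with a loss of $T^{1/4}$, which prevents the argument from closing. We therefore propagate a truncated $\dot H^{-1/2}$ norm of $Ju$ as well.

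#### 1.3.3. Integration by parts in time

We must then estimate $J(|u|^2u)=2|u|^2Ju-u^2\overline{Ju}$ in this negative norm. The first term is manageable because the rescaled density $|u|^2$ stays bounded in a multiplier space.

The second term can create slow waves from fast ones. Away from the origin this interaction is not resonant in time, and we remove it by a normal form in the sense of Shatah [Sh]. Near the origin, the solution is small by local decay.

### 1.4. Outline and notation

Section 2 contains linear preliminaries, and Section 3 proves the smoothing estimates. Section 4 sets up the stopping-time argument. Section 5 proves the weighted estimates, and Section 6 derives the asymptotics. Appendix A recalls the local theory.

We write $\|\cdot\|$ for the $L^2(\mathbb R)$ norm, $\|\cdot\|_1$ for the $L^1(\mathbb R)$ norm, and $\Delta=\partial_x^2$. Sums over $S,T$ run over $1,2,4,\dots$. We put $\ell(r)=\log(er)$, so that $\ell(T)\le\ell(S)\ell(T/S)$ for $S\le T$. Implicit constants may depend on $V,\sigma,\delta$.

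In Itô form, the potential terms in (1.1) are $\mathsf Vu\,dt+\sigma u\,dB$, where
$$\mathsf V=V-\tfrac i2\sigma^2 .$$
Fix a smooth function $\chi_+$ equal to $0$ for $x\le3/2$ and to $1$ for $x\ge2$, and let $\chi_-(x)=\chi_+(-x)$. Finally, $g^{\rm odd}(x)=g(x)-g(-x)$.

## 2. Preliminaries

### 2.1. The free flow

We use the following smoothing estimates of Kenig–Ponce–Vega [KPV]:
$$\sup_x\|e^{it\Delta}g\|_{L^2_t}\lesssim\|g\|_{\dot H^{-1/2}},\qquad \Big\|\int e^{-is\Delta}G\,ds\Big\|_{\dot H^{1/2}}\lesssim\|G\|_{L^1_xL^2_s},\tag{2.1}$$
$$\sup_x\Big\|\partial_x\int_1^te^{i(t-s)\Delta}G\,ds\Big\|_{L^2_t}\lesssim\|G\|_{L^1_xL^2_s}.\tag{2.2}$$

If $g$ is odd and supported in $I$, then
$$\|e^{it\Delta}g\|_{H^1(I)}\lesssim t^{-3/2}\|g\|,\qquad t>0.\tag{2.3}$$
Indeed, the kernel of $\partial_xe^{it\Delta}$ is $O(|x-y|t^{-3/2})$, and $e^{it\Delta}g$ vanishes at $x=0$.

Define
$$\|g\|_{Z_T}^2=\int\Big(1+\frac1{|k|+1/T}\Big)|\hat g(k)|^2dk .$$
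For $S\le T$, the definition gives
$$\|g\|_{Z_T}\lesssim\|g\|_{Z_S}+\ell(T/S)\sup_{|k|\le1/S}|\hat g(k)|.\tag{2.4}$$
In particular,
$$\|g\|_{Z_T}\lesssim\|g\|+\ell(T)\|g\|_1,\qquad \|\partial_xg\|_{Z_T}\lesssim\|g\|_{H^1}.\tag{2.5}$$

For functions of $(t,x)$, put
$$[f]_T=\sup_{1\le t\le2T}\|f(t)\|_{Z_T}+\sup_x\|f(\cdot,x)\|_{L^2(1,2T)} .$$
Then
$$[e^{i(t-t_0)\Delta}g]_T\lesssim\|g\|_{Z_T},\qquad \Big[\int_1^te^{i(t-s)\Delta}G\,ds\Big]_T\lesssim\int_1^{2T}\|G(s)\|_{Z_T}ds.\tag{2.6}$$
For the first bound, apply (2.1) to frequencies $|k|\ge1/T$ and Bernstein's inequality to the remaining ones. The second follows by Minkowski's inequality.

### 2.2. An absorbing potential

Let $V_0,\sigma_0$ be real, bounded and supported in $[-1,1]$, with $\sigma_0\not\equiv0$. Put
$$H_0=-\partial_x^2+V_0-\tfrac i2\sigma_0^2,\qquad U(t)=e^{-itH_0}.$$
Then
$$\|U(t)\phi\|^2+\int_0^t\|\sigma_0U(s)\phi\|^2ds=\|\phi\|^2.\tag{2.7}$$
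For $\operatorname{Im}z>0$, let $R(z)=(H_0-z)^{-1}=i\int_0^\infty e^{izt}U(t)\,dt$. We take $k=\sqrt z$ in the closed first quadrant. A solution is called *outgoing* if it is a multiple of $e^{ik|x|}$ on each side of $I$.

**Lemma 2.1.**

1. *As an operator on $L^2(I)$, $R(z)$ extends continuously to $\operatorname{Im}z\ge0$. It is compact, has norm $O(\langle z\rangle^{-1/2})$, and gives the outgoing solution.*
2. *The map $G\mapsto\int_0^tU(t-s)G\,ds$ is bounded on $L^2(\mathbb R_+\times I)$. The map $\Gamma:\phi\mapsto U(\cdot)\phi$ is compact from $L^2(I)$ to $L^2(\mathbb R_+\times I)$.*
3. *The number $\theta:=\|\sigma_0\Gamma\|$ is strictly less than $1$.*

*Proof.* (1) Suppose $(H_0-z)\psi=0$ and $\psi$ is outgoing. Multiplying by $\bar\psi$, integrating over $I$ and taking imaginary parts gives
$$\operatorname{Re}k\,\big(|\psi(3)|^2+|\psi(-3)|^2\big)+\tfrac12\|\sigma_0\psi\|^2+\operatorname{Im}z\int_I|\psi|^2=0 .$$
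Thus $\sigma_0\psi=0$, and $\psi=0$ by ODE uniqueness. The Wronskian of the two Jost solutions therefore never vanishes, even at $z=0$. Hence the Green function is continuous in $z$.

The free resolvent $R_0(z)$ has kernel $\frac i{2k}e^{ik|x-y|}$. For large $z$, the norm bound follows from
$$R=\big(1+R_0(V_0-\tfrac i2\sigma_0^2)\big)^{-1}R_0 .\tag{2.8}$$

(2) The first assertion follows from (1) and Plancherel's theorem in time.

For the second, Plancherel's theorem in $k$ gives
$$\int_\Lambda^\infty|R_0(\lambda)\phi(x)|^2d\lambda=\int_{\sqrt\Lambda}^\infty\Big|\int e^{ik|x-y|}\phi(y)\,dy\Big|^2\frac{dk}{2k}\lesssim\Lambda^{-1/2}\|\phi\|^2 .$$
Also, $\|R_0(\lambda)\|\le|\lambda|^{-1}$ for $\lambda<0$. By (2.8), the map $\phi\mapsto R(\lambda)\phi$ into $L^2(\{|\lambda|>\Lambda\}\times I)$ has norm tending to zero as $\Lambda\to\infty$. Its part on $|\lambda|\le\Lambda$ is Hilbert–Schmidt.

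The bounded analytic function $R(z)\phi$ is the Poisson integral of its boundary values. Plancherel's theorem in time now shows that $\Gamma$ is compact.

(3) By (2.7), $\theta\le1$. If $\theta=1$, compactness gives a nonzero $\phi\in L^2(I)$ with $\|U(t)\phi\|\to0$. Consequently,
$$\nu\int_{\mathbb R}\|R(\lambda+i\nu)\phi\|^2d\lambda=2\pi\nu\int_0^\infty e^{-2\nu t}\|U(t)\phi\|^2dt\longrightarrow0\qquad(\nu\downarrow0).$$
For $\psi=R(\lambda+i\nu)\phi$, we have
$$\nu\|\psi\|^2_{L^2(|x|>3)}=\operatorname{Re}k\,\big(|\psi(3)|^2+|\psi(-3)|^2\big).$$
By Fatou's lemma and continuity, $R(\lambda)\phi$ vanishes outside $I$ for every $\lambda>0$.

Let $\Psi(z)$ solve $(H_0-z)\Psi=\phi$ and vanish for $x\le-3$. As an $L^2(I)$-valued function of $z$, it is entire and is $O(e^{C|z|^{1/2}})$. Its Cauchy data at $x=3$ vanish for $z>0$, hence for all $z$. Thus $\Psi(z)\in H^2(\mathbb R)$, and pairing the equation with $\Psi(z)$ gives
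$$(|\operatorname{Im}z|-C)\|\Psi(z)\|\le\|\phi\| .$$
The Phragmén–Lindelöf theorem in the left and right half-planes shows that $\Psi$ is bounded. It is therefore constant, and it tends to zero as $z\to i\infty$. Hence $\phi=0$, a contradiction. ∎

## 3. Local smoothing estimates

### 3.1. White noise

**Proposition 3.1.** *Condition (A) implies the local smoothing property.*

*Proof.* Take $V_0=V$ and $\sigma_0=\sigma$. The solution of (1.2) satisfies
$$u=u^0-i\int_1^tU(t-s)\sigma u\,dB,\qquad u^0=U(t-1)\phi-i\int_1^tU(t-s)F\,ds .$$
Lemma 2.1(2) gives $\|u^0\|_{\mathbb L}\lesssim\|\phi\|+\|F\|_{\mathbb L}$.

Work first on a finite time interval, where all norms are finite. Itô's isometry and Fubini's theorem give
$$\|\sigma u\|_{\mathbb L}\le\|\sigma u^0\|_{\mathbb L}+\theta\|\sigma u\|_{\mathbb L},\qquad \|u\|_{\mathbb L}\le\|u^0\|_{\mathbb L}+\|\Gamma\|\,\|\sigma u\|_{\mathbb L}.$$
Since $\theta<1$, the required estimate follows, with a constant independent of the interval. ∎

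Expanding around the absorbing semigroup is standard in the theory of open quantum systems [Da]. Lemma 2.1(3) says that a localized state has a uniformly positive chance of escaping before it is absorbed.

### 3.2. Periodic potentials

**Proposition 3.2.** *Condition (B) implies the local smoothing property.*

*Proof.* Take $V_0=0$ and any $\sigma_0$ as in Section 2.2. Put $Q=V+\frac i2\sigma_0^2$. With $u^0$ defined by the same formula as above,
$$u=u^0-i\int_1^tU(t-s)Qu\,ds .$$
Extend all functions by zero to $t<1$. For $z=\mu+i\nu$ with $\nu>0$, define
$$u_z(t)=\sum_{n\in\mathbb Z}e^{iz(t+2\pi n/\omega)}\,u(t+2\pi n/\omega).$$
Let $\mathcal K=L^2\big((\mathbb R/\tfrac{2\pi}\omega\mathbb Z)\times I\big)$. The function $e^{-\nu t}u$ is square integrable, because $\|u(t)\|$ grows at most polynomially. By Plancherel's theorem,
$$\int_0^\omega\|u_{\mu+i\nu}\|_{\mathcal K}^2d\mu=\omega\,\|e^{-\nu t}u\|_{\mathbb L}^2 .$$
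The integral equation becomes
$$(1+\mathcal R(z)Q)u_z=u^0_z,$$
where $\mathcal R(z)$ acts as $R(z+j\omega)$ on the mode $e^{-ij\omega t}$. By Lemma 2.1(1), $\mathcal R(z)$ is compact and norm continuous for $\operatorname{Im}z\ge0$.

We claim that $1+\mathcal R(\mu)Q$ is injective for real $\mu$. Let $q=\sum_jq_j(x)e^{-ij\omega t}$ be in its kernel. Each $q_j$ extends to an outgoing solution of
$$(-\partial_x^2-\mu-j\omega)q_j=-(Vq)_j .$$
Multiply by $\bar q_j$, integrate over $I$, take imaginary parts and sum in $j$. Since $V$ is real,
$$\sum_{\mu+j\omega>0}\sqrt{\mu+j\omega}\,\big(|q_j(3)|^2+|q_j(-3)|^2\big)=0 .$$
Thus the modes with $\mu+j\omega>0$ vanish for $|x|\ge1$. Those with $\mu+j\omega<0$ decay exponentially there, and the sum of their squared $L^2$ norms is finite. A mode with $\mu+j\omega=0$ is constant on each side. Hence $e^{-i\mu t}q$ is a solution of the type excluded by (B), and $q=0$.

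By the Fredholm alternative and continuity, $(1+\mathcal R(z)Q)^{-1}$ is uniformly bounded for $0\le\mu\le\omega$ and small $\nu\ge0$. Therefore $\|e^{-\nu t}u\|_{\mathbb L}\lesssim\|u^0\|_{\mathbb L}$. Let $\nu\downarrow0$. ∎

**Remark 3.3.** Suppose $-\partial_x^2+V_0$ has no eigenvalue and no zero resonance. Let $V_1$ be $2\pi$-periodic in time with mean zero. Then $V_0+V_1(\omega t,x)$ has the local smoothing property for large $\omega$, whatever the size of $V_1$.

Indeed, parts (1) and (2) of Lemma 2.1 use only the nonvanishing of the Wronskian, so they hold for this $V_0$ with $\sigma_0=0$. For $|\mu|\le\omega/2$, we have $\mathcal R(\mu)=R(\mu)\Pi_0+O(\omega^{-1/2})$, where $\Pi_0$ is the time average. Since $(R(\mu)\Pi_0V_1)^2=0$, the operator $1+\mathcal R(\mu)V_1$ is invertible for large $\omega$.

### 3.3. A derivative and a time weight

**Proposition 3.4.** *Assume the local smoothing property, and let $1/2<\gamma<1$. For $\phi,F$ as in Definition 1.1, the solution of (1.2) satisfies*
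$$\|t^\gamma u\|_{\mathbb H}\lesssim\|\phi\|_{H^1}+\|t^\gamma F\|_{\mathbb L}.$$

*Proof.* All estimates are first made on finite time intervals, with uniform constants.

*Step 1: the derivative.* By density, we may assume that $F$ takes values in $H^1$. Write $u$ by the free Duhamel formula. Estimates (2.1), (2.2) and Itô's isometry give
$$\|u_x\|_{\mathbb L}^2\lesssim\|\phi\|_{H^1}^2+\|F\|_{\mathbb L}^2+\|u\|_{\mathbb L}^2+\mathbb E\int\|\sigma u\|_{\dot H^{1/2}}^2dt .$$
The last term is $O(\|u\|_{\mathbb L}\|u\|_{\mathbb H})$. Hence
$$\|u\|_{\mathbb H}\lesssim\|\phi\|_{H^1}+\|F\|_{\mathbb L}.\tag{3.1}$$

*Step 2: a commutator.* Let $p(t)=(1+\eta(t-1))^\gamma$, where $0<\eta\le1$. The functions $u_\pm=(\chi_\pm u)^{\rm odd}$ solve free equations with data $\phi_\pm=(\chi_\pm\phi)^{\rm odd}$ and sources
$$G_\pm=\big(\chi_\pm F+[\partial_x^2,\chi_\pm]u\big)^{\rm odd}.$$
These sources are odd and supported in $I$. Define
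$$e_\pm(t)=(p(t)-1)e^{i(t-1)\Delta}\phi_\pm-i\int_1^t(p(t)-p(s))e^{i(t-s)\Delta}G_\pm(s)\,ds .$$
Then $(i\partial_t+\partial_x^2)e_\pm=ip'u_\pm$ and $e_\pm(1)=0$.

The integral operator with kernel
$$\frac{p(t)-p(s)}{p(s)(t-s)^{3/2}}\,\mathbf 1_{1<s<t}$$
has norm $O(\eta^{1/2})$ on $L^2(1,\infty)$. By scaling, it suffices to check this for $\eta=1$. For $t\le2s$, the kernel is $O(\min\{(t-s)^{-1/2},(t-s)^{-3/2}\})$, and Young's inequality applies. For $t>2s$, it is $O(t^{\gamma-3/2}s^{-\gamma})$, which is Hilbert–Schmidt.

Using (2.3), and conservation of the $H^1$ norm for the first term of $e_\pm$ when $t\le2$, we obtain
$$\|e_\pm\|_{\mathbb H}\lesssim\|\phi\|_{H^1}+\eta^{1/2}\big(\|pF\|_{\mathbb L}+\|pu\|_{\mathbb H}\big).\tag{3.2}$$

*Step 3: absorption.* The cutoffs $\chi_\pm$ vanish on the supports of $V$ and $\sigma$. Thus $pu-\sum_\pm\chi_\pm e_\pm$ solves (1.2) with data $\phi$ and the adapted source
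$$pF+ip'(1-\chi_+^2-\chi_-^2)u-\sum_\pm[\partial_x^2,\chi_\pm]e_\pm .$$
This source is supported in $I$. Since $p'\le\eta p$, estimates (3.1) and (3.2) imply
$$\|pu\|_{\mathbb H}\lesssim\|\phi\|_{H^1}+\|pF\|_{\mathbb L}+\eta^{1/2}\|pu\|_{\mathbb H}.$$
Fix $\eta$ small enough to absorb the last term. ∎

## 4. The basic set-up

From now on we assume the local smoothing property. Set
$$\xi=\frac x{2t},\qquad \mathcal Tg(t,x)=(2t)^{-1/2}e^{ix^2/4t}g(t,\xi),\qquad u=\mathcal Tw,\qquad v=Ju=\mathcal T(iw_\xi).$$
The map $\mathcal T$ is an $L^2$ isometry, and $\|\mathcal Tg\|_1=(2t)^{1/2}\|g\|_1$. It satisfies
$$(i\partial_t+\partial_x^2)\mathcal T=\mathcal T\Big(i\partial_t+\frac{\partial_\xi^2}{4t^2}\Big),\qquad(\partial_x-i\xi)\mathcal T=\mathcal T\,\frac{\partial_\xi}{2t}.\tag{4.1}$$
Along each sample path,
$$iw_t+\frac{w_{\xi\xi}}{4t^2}=\frac\kappa{2t}|w|^2w\qquad\text{for }|\xi|>\frac1{2t}.\tag{4.2}$$
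Since $V$ and $\sigma$ are real, the continuity equation holds on the whole line:
$$\partial_t|w|^2=-\frac1{2t^2}\partial_\xi\operatorname{Im}(\bar ww_\xi).\tag{4.3}$$
In particular, $\|w(t)\|=\|u_0\|\le\varrho$.

Define the nondecreasing, right-continuous, adapted process
$$\mathcal A(t)^2=\sum_{S\le t}S^{-2\delta}\sup_{S\le s\le\min(2S,t)}\|v(s)\|_{Z_S}^2+\int_1^ts^{2-2\delta}\|u(s)\|_{H^1(I)}^2ds .$$
Let $\tau$ be the infimum of the times at which $\mathcal A>\varrho$, or the lifetime of $u$ if there is no such time.

**Lemma 4.1.** *For $1\le s\le t<\tau$,*
$$\|w_\xi(t)\|\lesssim\varrho t^\delta,\qquad \big\||w(t)|-|w(s)|\big\|_{L^\infty}\lesssim\varrho s^{-1/4+\delta},\tag{4.4}$$
$$|w(t,\xi)|\lesssim\varrho\min\{1,|\xi|+t^{-1/2}\}^{1/2-2\delta},\tag{4.5}$$
$$\big\||w(t)|^2\big\|_{H^{3/5}}\lesssim\varrho^2.\tag{4.6}$$

*Proof.* The first bound follows from the definition of $\tau$.

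Fix a real function $\varphi\in C_c^\infty$ with $\|\varphi\|=1$, and put
$$m(t)=\|K^{1/2}\varphi(K(\cdot-\xi_0))\,w(t)\| .$$
By Cauchy–Schwarz and (4.3),
$$\big|m-|w(\xi_0)|\big|\lesssim K^{-1/2}\|w_\xi\|,\qquad |m'|\lesssim t^{-2}K^{3/2}\|w_\xi\| .$$
Taking $K=s^{1/2}$ proves the second bound in (4.4) for $t\le2s$. Dyadic summation gives the general case. In particular, $\|w(t)\|_{L^\infty}\lesssim\varrho$.

If $2\le s<\tau$, the integral in $\mathcal A$ provides a time $s'\in[s/2,s]$ with $|w(s',0)|\lesssim\varrho s^{-1+\delta}$. By (4.4),
$$|w(s,\xi)|\lesssim\varrho s^{-1/4+\delta}\qquad\text{for }|\xi|\le s^{-1/2}.$$
This is also true for $s\le2$. To obtain (4.5), choose $s=(|\xi|+t^{-1/2})^{-2}$ whenever this is at least $1$, and use (4.4) again.

Finally, let $P_K$ be a Littlewood–Paley projection with $K\ge1$. If $t\le K^2$, then
$$\|P_K|w(t)|^2\|\lesssim\varrho^2K^{-1}t^\delta\le\varrho^2K^{-1+2\delta}.$$
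If $t>K^2$, equation (4.3) shows that the change after time $K^2$ has norm at most
$$C\varrho^2K\int_{K^2}^\infty s^{-2+\delta}ds\lesssim\varrho^2K^{-1+2\delta}.$$
Summing in $K$, and using $\||w|^2\|\lesssim\varrho^2$ for low frequencies, proves (4.6). ∎

By Lemma 4.1 and Appendix A, the solution almost surely exists beyond $\tau$ whenever $\tau$ is finite. We switch off the nonlinearity at that time. Thus, in Section 5, $u$ denotes the global solution with nonlinear term
$$N=\kappa\mathbf 1_{t<\tau}|u|^2u,$$
and $\mathcal A$ is defined using this solution.

## 5. Weighted estimates

This section proves the following proposition.

**Proposition 5.1.** *We have $\mathbb E\,\mathcal A(\infty)^2\lesssim\varepsilon^2+\varrho^6$.*

### 5.1. The cubic term

The next estimate holds along each sample path.

**Proposition 5.2.** *For $\chi\in\{1,\chi_+,\chi_-\}$, let*
$$\mathcal D^\chi(t)=\int_1^te^{i(t-s)\Delta}J(\chi N)(s)\,ds .$$
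*Then $\sum_TT^{-2\delta}[\mathcal D^\chi]_T^2\lesssim\varrho^6$.*

*Proof.* Let $I_S=[S,2S]\cap[1,\tau)$ and
$$\alpha_S=\sup_{I_S}\|v\|_{Z_S}+\|tu\|_{L^2(I_S;H^1(I))},$$
with $\alpha_S=0$ if $I_S$ is empty. Then $\sum_SS^{-2\delta}\alpha_S^2\lesssim\varrho^2$.

Call a function $G$ on $I_S$ *admissible* if
$$\Big[\int_{I_S\cap[1,t]}e^{i(t-s)\Delta}G\,ds\Big]_T\lesssim\varrho^2\ell(T/S)\alpha_S\qquad\text{for all }T\ge S.\tag{5.1}$$
It suffices to show that $J(\chi N)$ is admissible, uniformly in $S$. Indeed, the proposition then follows from Young's inequality on the dyadic scales, since $\sum_{j\ge0}2^{-j\delta}\ell(2^j)<\infty$.

By (2.6), a sufficient condition for admissibility is
$$\|G(t)\|_{Z_T}\lesssim\varrho^2S^{-1}\ell(T/S)\alpha_S .\tag{5.2}$$
By (2.5), this holds in particular if
$$\|G(t)\|\lesssim\varrho^2S^{-1}\alpha_S,\qquad\|G(t)\|_1\lesssim\varrho^2S^{-1-1/32}\alpha_S .\tag{5.3}$$

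On $I_S$, we have
$$J(\chi N)=2it\chi'N+\chi JN,\qquad JN=\frac{i\kappa}{2t}\,\mathcal T\big(2|w|^2w_\xi+w^2\overline{w_\xi}\big).$$
By (4.5), $\|u\|_{L^\infty(I)}^2\lesssim\varrho^2S^{-3/2+2\delta}$. Hence
$$\int_{I_S}\big(\|t\chi'N\|+\|t\chi'N\|_1\big)\,dt\lesssim\varrho^2S^{-1+2\delta}\alpha_S,$$
so the first term is admissible by (2.5) and (2.6). For bounded $S$, the second term satisfies (5.3). We may therefore assume that $S$ is large.

**Step 1: the inner region.** Choose a power of two $\lambda_0$ with $S^{-3/8}\le\lambda_0<2S^{-3/8}$. Take a smooth dyadic partition
$$1=\beta_0(\xi)+\sum_{\lambda_0\le\lambda\le1}\beta_\lambda(\xi).$$
Here $\beta_0$ is supported in $|\xi|\le\lambda_0$. For $\lambda<1$, $\beta_\lambda$ is supported in $\lambda/2\le|\xi|\le2\lambda$. The last function $\beta_1$ is supported in $|\xi|\ge1/2$. The cutoff $\chi$ is locally constant on the support of $1-\beta_0$.

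By (4.5) and Cauchy–Schwarz,
$$\|\beta_0JN\|_1\lesssim\varrho^2S^{-1}\lambda_0^{1-4\delta}(\lambda_0S)^{1/2}\alpha_S\lesssim\varrho^2S^{-17/16+3\delta/2}\alpha_S .$$
Thus $\chi\beta_0JN$ satisfies (5.3).

**Step 2: the term containing $|w|^2$.** Put $\vartheta=\chi(1-\beta_0)$, regarded as a function of $\xi$, and $c=\vartheta|w|^2$. We have
$$\int\frac{|\vartheta(\xi)-\vartheta(\xi')|^2}{|\xi-\xi'|^{11/5}}\,d\xi'\lesssim(|\xi|+\lambda_0)^{-6/5}.$$
The difference-quotient characterization of $H^{3/5}$, together with (4.5) and (4.6), gives
$$\|c\|_{H^{3/5}}\lesssim\big\||w|^2\big\|_{H^{3/5}}+\big\|(|\xi|+\lambda_0)^{-3/5}|w|^2\big\|\lesssim\varrho^2 .$$

Multiplication by an $H^{3/5}$ function is bounded on $L^2$ and on $H^{\pm1/2}$. If $g(x)=g_*(x/2t)$ and $t\in[S,2S]$, then
$$\int\frac{|\hat g(k)|^2}{|k|+1/S}\,dk\simeq S^2\|g_*\|_{H^{-1/2}}^2 .$$
It follows that $\|cv\|_{Z_S}\lesssim\varrho^2\alpha_S$. For $|k|\le1/S$, duality also gives
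$$|\widehat{cv}(k)|\lesssim S\,\|ce^{-2itk\xi}\|_{H^{1/2}_\xi}\|v_*\|_{H^{-1/2}}\lesssim\varrho^2\alpha_S .$$
By (2.4), $t^{-1}cv$ satisfies (5.2).

**Step 3: smoothing the coefficient of the conjugate term.** Write $y=\overline{w_\xi}$. Let $\tilde w$ be the mollification of $w$ in $\xi$ at scale $K^{-1}$, where $K=\lambda_0S$. We use a smooth kernel of compact support. Then
$$\|t^{-1}\mathcal T((w^2-\tilde w^2)y)\|_1\lesssim\varrho^2S^{-1/2+\delta}K^{-1}\alpha_S\lesssim\varrho^2S^{-9/8+\delta}\alpha_S .$$
By (5.3), we may replace $w^2$ by $\tilde w^2$.

For each $\lambda$, define
$$a=t^{-1}\xi^{-2}\chi\beta_\lambda\tilde w^2,\qquad b=\mathcal T(ay).$$
It remains to prove that the sum over $\lambda$ of the functions $\xi^2b$ is admissible.

Since $K^{-1}\ll\lambda_0$, equation (4.2) holds at every point entering the definition of $\tilde w$ on the support of $\beta_\lambda$. On that support, Lemma 4.1 gives
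$$|\tilde w|\lesssim\varrho\lambda^{1/2-2\delta}\le\varrho S^\delta\lambda^{1/2},\qquad\|\tilde w\|_{L^2}\lesssim\varrho S^\delta\lambda,$$
$$\|\tilde w_\xi\|_{L^2}+K^{-1/2}\|\tilde w_\xi\|_{L^\infty}+K^{-1}\|\tilde w_{\xi\xi}\|_{L^2}\lesssim\varrho S^\delta .$$
Using (4.2) and $K\le\lambda S$, we also obtain
$$\|\tilde w_t\|_{L^2}\lesssim\varrho S^{-1+\delta}\lambda$$
on that support. Since $\lambda^{-1}\le K\le\lambda S$, the product rule yields
$$\|a\|+\|\xi a_\xi\|+S\|a_t\|+S^{-1}\|a_{\xi\xi}\|\lesssim\varrho^2S^{-1+2\delta}\lambda^{-1/2}.\tag{5.4}$$
Moreover,
$$\|\xi^jb\|\lesssim\varrho^2S^{-1}\lambda^{j-1-4\delta}\alpha_S\quad(j=0,1,2),\qquad\|b\|_1\lesssim\varrho^2S^{-1/4}\alpha_S .\tag{5.5}$$
The last bound follows from $\|b\|_1\lesssim S^{1/2}\|a\|\,\|y\|$ and (5.4).

**Step 4: integration by parts in time.** Differentiating and conjugating (4.2) gives
$$iy_t=\frac{y_{\xi\xi}}{4t^2}-r,\qquad |r|\lesssim\varrho^2t^{-1}|y|,$$
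on the support of $a$. Hence, in distributions,
$$\Big(i\partial_t+\frac{\partial_\xi^2}{4t^2}\Big)(ay)=\frac{(ay)_{\xi\xi}-(a_\xi y)_\xi}{2t^2}+\Big(ia_t+\frac{a_{\xi\xi}}{4t^2}\Big)y-ar .$$
Use (4.1) and the identity
$$(\partial_x-i\xi)^2b=\partial_x^2b-2i\partial_x(\xi b)+\frac i{2t}b-\xi^2b .$$
This gives
$$\xi^2b=-\tfrac12(i\partial_t+\partial_x^2)b+\partial_x^2b-2i\partial_x(\xi b)+r_1+\partial_xr_2,\tag{5.6}$$
where
$$r_2=-\frac1{2t}\mathcal T(a_\xi y),\qquad r_1=\frac i{2t}b-i\xi r_2+\frac12\mathcal T\Big[\Big(ia_t+\frac{a_{\xi\xi}}{4t^2}\Big)y-ar\Big].$$
By (5.4) and Cauchy–Schwarz,
$$\|r_1\|_1+\lambda\|r_2\|_1\lesssim\varrho^2S^{-3/2+2\delta}\lambda^{-1/2}\alpha_S\lesssim\varrho^2S^{-5/4}\alpha_S .\tag{5.7}$$

Let $P$ be a smooth Fourier multiplier in $x$, equal to $1$ for $|k|\le\lambda$ and to $0$ for $|k|\ge2\lambda$. We estimate $(1-P)(\xi^2b)$ directly and apply (5.6) to $P(\xi^2b)$. By (5.5),
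$$
\begin{aligned}
&\|(1-P)(\xi^2b)\|_{Z_T}+\|P\partial_x^2b\|_{Z_T}+\|P\partial_x(\xi b)\|_{Z_T}\\
&\qquad\lesssim\lambda^{-1/2}\|\xi^2b\|+\lambda^{3/2}\|b\|+\lambda^{1/2}\|\xi b\|\lesssim\varrho^2S^{-1}\lambda^{1/2-4\delta}\alpha_S .
\end{aligned}
$$
This is summable over $\lambda$. By (5.7),
$$\|P(r_1+\partial_xr_2)\|_{Z_T}\lesssim\ell(T)\varrho^2S^{-5/4}\alpha_S .$$
There are $O(\ell(S))$ values of $\lambda$, so the sum of all these terms satisfies (5.2).

Finally, with $t'=\min(t,2S,\tau)\ge S$,
$$\int_S^{t'}e^{i(t-s)\Delta}(i\partial_s+\partial_x^2)Pb\,ds=i\,e^{i(t-t')\Delta}Pb(t')-i\,e^{i(t-S)\Delta}Pb(S).$$
By (2.6), Bernstein's inequality and (5.5), the $[\cdot]_T$ norm of this expression is at most
$$C\sup_{I_S}\big(\|Pb\|_{Z_T}+S^{1/2}\|Pb\|_{L^\infty}\big)\lesssim\sup_{I_S}\big(\ell(T)\|b\|_1+S^{1/2}\lambda^{1/2}\|b\|\big)\lesssim\ell(T)\varrho^2S^{-1/4}\alpha_S .$$
Its sum over $\lambda$ satisfies (5.1). This completes the proof. ∎

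### 5.2. Improved local decay

**Proposition 5.3.** *We have $\|t^{1-\delta}u\|_{\mathbb H}\lesssim\varepsilon+\varrho^3$.*

*Proof.* Let $f_\pm$ be the odd solutions of
$$(i\partial_t+\partial_x^2)f_\pm=(\chi_\pm N)^{\rm odd},\qquad f_\pm(1)=(\chi_\pm u_0)^{\rm odd}.$$
The operator $J$ commutes with $i\partial_t+\partial_x^2$, and
$$Jg^{\rm odd}(x)=Jg(x)+Jg(-x).$$
By (2.5), $\|Jf_\pm(1)\|_{Z_T}\lesssim\varepsilon\ell(T)$. Proposition 5.2 and (2.6) therefore give
$$\sum_TT^{-2\delta}[Jf_\pm]_T^2\lesssim\varepsilon^2+\varrho^6 .$$
Since $f_\pm(t,0)=0$,
$$e^{-ix^2/4t}f_\pm(t,x)=\frac1{2it}\int_0^xe^{-ix'^2/4t}Jf_\pm(t,x')\,dx' .$$
Hence $t\|f_\pm\|_{H^1(I)}\lesssim\|Jf_\pm\|_{L^2(I)}$, and
$$\|t^{1-\delta}f_\pm\|_{\mathbb H}\lesssim\varepsilon+\varrho^3.\tag{5.8}$$

The function $u-\sum_\pm\chi_\pm f_\pm$ solves (1.2) with
$$\phi=(1-\chi_+^2-\chi_-^2)u_0,\qquad F=(1-\chi_+^2-\chi_-^2)N-\sum_\pm[\partial_x^2,\chi_\pm]f_\pm .$$
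Both are supported in $I$, and $F$ is adapted. The definition of $\tau$ and Lemma 4.1 give $\|t^{1-\delta}N\|_{\mathbb L}\lesssim\varrho^3$. Together with (5.8), this yields $\|t^{1-\delta}F\|_{\mathbb L}\lesssim\varepsilon+\varrho^3$. Apply Proposition 3.4 with $\gamma=1-\delta$. ∎

### 5.3. The potential and the noise

*Proof of Proposition 5.1.* Put $Y^2=\int_1^\infty t^{2-2\delta}\|u\|_{H^1(I)}^2dt$. Applying $J$ to the free Duhamel formula gives
$$v(t)=e^{i(t-1)\Delta}v(1)-i\mathcal D^1(t)-i\int_1^te^{i(t-s)\Delta}J(\mathsf Vu)\,ds-i\int_1^te^{i(t-s)\Delta}J(\sigma u)\,dB .$$
The first term has $Z_T$ norm $O(\varepsilon\ell(T))$. The second is controlled by Proposition 5.2.

For the third, write $J(\mathsf Vu)=x\mathsf Vu+2is\,\partial_x(\mathsf Vu)$. By (2.5), the contribution of $x\mathsf Vu$ has $Z_T$ norm at most
$$C\ell(T)\int_1^\infty\|u\|_{L^2(I)}ds\lesssim\ell(T)Y .$$
For the derivative term, use $\|\partial_xg\|_{Z_T}\lesssim\|g\|_{\dot H^{1/2}}+\|\partial_xg\|_{\dot H^{1/2}}$ and the second estimate in (2.1). Uniformly for $t\le2T$, its contribution is bounded by
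$$C\|su\|_{L^2((1,2T);H^1(I))}.$$

For the stochastic term, apply Doob's inequality and Itô's isometry in the Hilbert space $Z_T$. By (2.5),
$$\mathbb E\sup_{t\le2T}\Big\|\int_1^te^{-is\Delta}J(\sigma u)\,dB\Big\|_{Z_T}^2\lesssim\mathbb E\int_1^{2T}\big(\ell(T)^2+s^2\big)\|u\|_{H^1(I)}^2ds .$$

Multiply the squared estimates by $T^{-2\delta}$, sum in $T$ and take expectations. We obtain
$$\mathbb E\sum_TT^{-2\delta}\sup_{t\le2T}\|v(t)\|_{Z_T}^2\lesssim\varepsilon^2+\varrho^6+\mathbb E\,Y^2 .$$
Proposition 5.3 bounds $\mathbb E\,Y^2$ by $C(\varepsilon^2+\varrho^6)$, which proves the claim. ∎

## 6. Pointwise asymptotics and proof of Theorem 1.2

By Propositions 3.1 and 3.2, it suffices to assume the local smoothing property.

If $\tau<\infty$, then $\mathcal A(\infty)\ge\varrho$. Proposition 5.1 and Chebyshev's inequality give
$$\mathbb P(\tau<\infty)\le C(\varepsilon^2\varrho^{-2}+\varrho^4).$$
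When $\sigma=0$, the time $\tau$ is deterministic. Taking $\varrho=C_1\varepsilon$, with $C_1$ large and $\varepsilon$ small, makes the right side less than one. Hence $\tau=\infty$ in that case.

On $\{\tau=\infty\}$, the nonlinearity is never switched off. The estimates (1.3) follow from the definition of $\tau$ and Lemma 4.1.

It remains to prove (1.4). We use a version of the wave packet argument of [IT]. By (4.4), $|w(t)|$ converges uniformly to a continuous function $M$, and
$$\big\||w(t)|-M\big\|_{L^\infty}\lesssim\varrho t^{-1/4+\delta}.$$
Put $h(t,\xi)=e^{\frac{i\kappa}2M(\xi)^2\log t}\,w(t,\xi)$. We claim that
$$|h(t,\xi)-h(s,\xi)|\lesssim\varrho s^{-1/4+\delta},\qquad s\le t\le2s.\tag{6.1}$$

For $|\xi|\le2s^{-1/2}$, this follows from (4.5). For larger $|\xi|$, let $\tilde w$ be the mollification of $w$ with a kernel supported in $[-s^{-1/2},s^{-1/2}]$. By (4.4),
$$|w-\tilde w|\lesssim\varrho s^{-1/4+\delta},\qquad t^{-2}|\tilde w_{\xi\xi}|\lesssim\varrho s^{-5/4+\delta}.$$
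Equation (4.2) applies throughout the averaging interval and gives
$$i\tilde w_t=\frac\kappa{2t}M^2\tilde w+O(\varrho s^{-5/4+\delta}).$$
Integration in time proves (6.1).

By dyadic summation, $h(t)$ converges uniformly to a continuous function $W$, with error $O(\varrho t^{-1/4+\delta})$. Since $|W|=M$, this proves (1.4). Estimate (4.5) gives $W(0)=0$.

Finally, test (4.3) against a cutoff to $|\xi|\ge L$ with derivative $O(L^{-1})$. The integrability of $t^{-2}\|w_\xi(t)\|$ shows that the densities $|w(t)|^2$ are uniformly tight. Their uniform convergence and conservation of mass imply $\|W\|=\|u_0\|$. ∎

**Remark 6.1.** For the linear equation, $\kappa=0$, no stopping time is needed, and Section 5 gives $\mathbb E\,\mathcal A(\infty)^2\lesssim\varepsilon^2$. Lemma 4.1 uses no smallness and applies with $\varrho=\varepsilon+\mathcal A(\infty)$. Thus, under (A),
$$\mathbb E\,\sup_{t\ge1}\,t\|u(t)\|_{L^\infty}^2\lesssim\big(\|u_0\|_{H^1}+\|x^2u_0\|_{L^2}\big)^2 .$$
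In particular, the sharp linear decay rate holds almost surely, for any static potential and any nonzero noise in our class.

## Appendix A. Well-posedness

Let $\Sigma=\{u\in H^1:xu\in L^2\}$. The free flow is a strongly continuous group on $\Sigma$, and multiplication by $\mathsf V$ or $\sigma$ is bounded on $\Sigma$. The cubic term is Lipschitz on bounded sets and satisfies
$$\||u|^2u\|_\Sigma\lesssim\|u\|_{L^\infty}^2\|u\|_\Sigma .$$
Thus $e^{-it\Delta}u$ solves a stochastic differential equation in a Hilbert space with locally Lipschitz coefficients. The standard theory [DPZ, Chapter 7], applied with truncations, gives a unique maximal adapted solution with continuous paths. If its lifetime $\tau^*$ is finite, its $\Sigma$ norm is unbounded as $t\uparrow\tau^*$.

Suppose that $\tau\le\tau^*$ is a stopping time and that $\|u\|_{L^\infty}$ is bounded by a deterministic constant on $[1,\tau)$. Doob's and Gronwall's inequalities then give
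$$\mathbb E\sup_{t<\min(\tau,T)}\|u(t)\|_\Sigma^2<\infty$$
for every $T$. Hence $\tau<\tau^*$ almost surely on $\{\tau<\infty\}$, as used in Section 4.

Itô's formula gives $\partial_t|u|^2=-2\partial_x\operatorname{Im}(\bar uu_x)$ in distributions. This is equivalent to (4.3).
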